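# Robust Sparse Matrix Multiplication Below the Exponent 4/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given two matrices with $m$ nonzero entries, robust sparse matrix multiplication asks for the $k$ largest entries of their product, up to an error controlled by the remaining entries. Bringmann, Fischer and Nakos reduced this task to $O(\log^3 n)$ exact sparse products and obtained time $\widetilde O((m+k)^{1.346})$. Recent bounds for rectangular matrix multiplication lower this exponent to $4/3$. That approach cannot go further, even if $\omega=2$.

We solve the problem in time $\widetilde O((m+k)\,k^{1/3-\delta})$ for an absolute constant $\delta>0$. This also brings exact sparse matrix multiplication below the exponent $4/3$. The main step multiplies a sparse $n\times n$ matrix by a dense $n\times\sqrt n$ matrix in truly subquadratic time. We also sharpen the reduction itself, which now makes $O(\log^2 n)$ calls and solves no knapsack problem.

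## 1 Introduction

A matrix product often consists of a few entries that matter and many that are small but nonzero. Output-sensitive algorithms gain nothing on such products. Pagh [Pag13] proposed to treat the small entries as noise, in the manner of sparse recovery. We use the formulation of Bringmann, Fischer and Nakos [BFN26], where $X_{-k}$ is $X$ with its $k$ entries of largest magnitude set to zero.

**Definition 1 (Robust Sparse Matrix Multiplication).** The input consists of $A,B\in\mathbb R^{n\times n}$, with $m$ nonzero entries in total, and an integer $k\ge1$. The output is a matrix $C$ with
$$\|AB-C\|_\infty\le \|(AB)_{-k}\|_F/\sqrt k .$$

Pagh's algorithm takes time $\widetilde O(m+nk)$. The main theorem of [BFN26] gives time $O(n\log^4n+\log^3n\cdot T(n,m,k))$, where $T(n,m,k)$ is the cost of an exact product with $m$ nonzero inputs and $k$ nonzero outputs. With the exact algorithm of Abboud, Bringmann, Fischer and Künnemann [ABFK24], this is $\widetilde O((m+k)^{1.346})$.

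Since then, OpenAI [Ope26] has proved $\omega\le9/4$, and Uznański [Uzn26] has extended the argument to $\omega(1,\frac12,1)=2$. These bounds improve the running time to $(m+k)^{4/3+o(1)}$.

Faster dense multiplication cannot help any more. The bottleneck is an $N\times N$ matrix with $N^{3/2}$ nonzeros times a dense $N\times\sqrt N$ matrix. Here $m,k=\Theta(N^{3/2})$, and both the naive algorithm and an optimal dense algorithm take time about $N^2=\Theta(m^{4/3})$.

### 1.1 Main Result: Beating 4/3

**Theorem 2 (Main Theorem).** There is a constant $\delta>0$ such that robust sparse matrix multiplication can be solved, with high probability, in time $\widetilde O((m+k)\,k^{1/3-\delta})$.

To our knowledge, this is new even without noise.

**Corollary 3.** A product with $m$ nonzero inputs and $m_{\rm out}$ nonzero outputs can be computed exactly, with high probability, in time $\widetilde O((m+m_{\rm out})^{4/3-\delta})$.

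The constant $\delta$ is very small, and we do not compute it. Theorem 2 has two ingredients. The first saves a logarithmic factor in the number of calls made by the reduction of [BFN26]. Call the product of an $x\times y$ and a $y\times z$ matrix *compressed* if $x,y,z\le n$, $xz\le k$, and the factors have at most $m$ nonzeros in total.

**Theorem 4 (Reduction).** Robust sparse matrix multiplication reduces, with high probability, to $O(\log^2n)$ compressed products and $O(m\log^2n+k\operatorname{polylog}n)$ additional time. In particular, it is in time $O(\log^2n\cdot T(n,m,k)+k\operatorname{polylog}n)$.

The robust problem contains the exact one, so a polynomial gain also requires a faster exact algorithm. This is the second ingredient and the bulk of our work.

**Theorem 5 (Sparse Times Dense).** For every $\kappa\in(0,1]$ there is $\gamma=\Omega(\kappa^6)$ such that an $n\times n$ matrix with at most $n^{2-\kappa}$ nonzeros can be multiplied by any $n\times\lfloor\sqrt n\rfloor$ matrix in expected time $O(n^{2-\gamma})$.

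### 1.2 Related Work: Selected Entries of Thin Products

The closest earlier result is due to Alman and Vassilevska Williams [AV26]. They compute a sparse set of entries of an $n\times d$ by $d\times n$ product in truly subquadratic time for $d\le n^{0.12}$. That problem has the same trilinear form as a sparse-times-dense product of width $d$. Majdoddin [Maj26] extends the range to $d\le n^{0.172}$. Karingula and Lovett [KL26] simplify the proof and ask about larger $d$. We need $d=\sqrt n$, the largest width for which even time $n^{2+o(1)}$ is known for dense products.

Our recursion in Section 4 follows the pruning and input-sharing ideas of [AV26], and counts operations with a fractional power as in [KL26]. The identity to which it is applied is new. We obtain it by carrying the spectral argument of [Ope26, Uzn26] over to tensors with weighted outputs. Constructions taken from those papers are marked where they occur.

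### 1.3 Technical Overview

**Weighted rank.** In a bilinear algorithm, charge $q^\theta$ for a multiplication that feeds $q$ outputs, where $\theta>0$ is small. If only a $\varrho$-fraction of the outputs matters, such a multiplication is needed with probability at most $(\varrho q)^\theta$. It therefore suffices to multiply $n\times\sqrt n$ by $\sqrt n\times n$ at total charge $n^{2+o(\theta)}$. The known rank bound gives only $n^{2+O(\theta)}$.

**Changing the output basis.** The proof of $\omega(1,\frac12,1)=2$ takes linear combinations of outputs freely, whereas we pay for them. We show that, in the only case that matters, an arbitrary change of basis among $\operatorname{poly}(1/\theta)$ blocks of outputs costs only about $\theta^{5/4}$ on the logarithmic scale.

**Paying once per scale.** The argument enlarges polynomial products in many tiny steps, and even this cost is too much to pay at every step. We use a potential that maximizes over all block bases and includes a fixed auxiliary factor. The total cost is then about $\theta^{5/4}$ each time the degree triples.

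### 1.4 Outline

Section 2 lists the results we import. Section 3 proves the weighted rank bound, with two general lemmas deferred to Appendix A. Section 4 derives Theorem 5. Section 5 proves Theorem 4, Theorem 2 and Corollary 3.

## 2 Preliminaries

**Notation.** Logarithms are natural, and $H(\pi)$ is the entropy of a distribution $\pi$. We assume $k\le n^2$ and, after discarding empty rows and columns, $n\le m$. The exponent of multiplying $n^a\times n^b$ by $n^b\times n^c$ is $\omega(a,b,c)$. It is symmetric, homogeneous and convex.

**Machine Model.** As in [BFN26], entries are $O(\log n)$-bit fixed-precision numbers on a word RAM, or arbitrary reals on a real RAM. High probability means $1-n^{-c}$ for any desired constant $c$.

### 2.1 Tools

**Lemma 6 ([Uzn26, Corollary 1.2]).** In characteristic zero, $\omega(1,b,1)\le1+b+\frac1{4b}$ for all $b\ge\frac12$. In particular, $\omega\le\frac94$, and $\omega(1,\frac12+u,1)\le2+2u^2$ for $u\ge0$.

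**Lemma 7 (Tail Estimation [BFN26], after [NS19]).** For each $t\ge0$ there is a random matrix with $O(\log n)$ rows, whose entries are computable in constant time, with the following property. From its product with $x\in\mathbb R^n$ one obtains, in time $O(\log n)$ and with high probability, a number $v$ with $\frac1{64}\|x_{-512t}\|_2^2\le v\le\|x_{-t}\|_2^2$.

**Lemma 8 (ExpanderSketch [LNNT16] with Count-Sketch [CCF02]).** For each $s\ge1$ there is a random matrix with $O(s\log n)$ rows and the following properties. Each column has $O(\log n)$ nonzeros and is computable in time $O(\log n)$. From its product with $x\in\mathbb R^n$ one obtains, in time $s\operatorname{polylog}n$ and with high probability, an $O(s)$-sparse $x'$ with $\|x-x'\|_\infty\le\|x_{-s}\|_2/\sqrt s$.

## 3 An Identity of Small Weighted Rank

This section proves the following theorem.

**Theorem 9.** For every sufficiently small $\theta>0$ there are integers $a\ge2$ and $d\in[a^{1/2+\theta},a]$, and nonzero complex linear forms $f_\rho,g_\rho,c_\rho$, such that
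$$\sum_{i,j\in[a]}\sum_{l\in[d]}X_{il}Y_{lj}Z_{ij}=\sum_\rho f_\rho(X)g_\rho(Y)c_\rho(Z)
\qquad\text{and}\qquad \sum_\rho q_\rho^{\,\theta}\le a^{2+3\theta^{6/5}}.$$
Here $q_\rho$ is the number of nonzero coefficients of $c_\rho$.

### 3.1 Weighted Tensors and Their Characters

A *tensor* $T$ is a finite list of complex bilinear forms $T_j(X,Y)$, called its *outputs*, each with a positive *weight*. Weights are $1$ unless stated otherwise. We write $|T|$ for the number of outputs, and $T^\top$ for $T$ with its two inputs exchanged. We also view $T$ as the trilinear form $\sum_jT_j(X,Y)Z_j$, with *legs* $X,Y,Z$. Direct sums keep weights, and tensor products multiply them.

Write $U\le T$ if
$$U_i(X,Y)=\sum_jC_{ij}T_j(\phi X,\psi Y)$$
for linear maps $\phi,\psi$ and a matrix $C$ that respects weights: for every $j$, the outputs $i$ with $C_{ij}\neq0$ have total weight at most the weight of $T_j$. This relation is transitive and compatible with $\oplus$ and $\otimes$. It allows arbitrary input substitutions, as well as deleting, permuting and rescaling outputs. Every tensor is at most the direct sum of the parts of any partition of its outputs.

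Let $\langle K\rangle$ denote $K$ independent scalar products. Let $\langle a,b,c\rangle$ denote the product of an $a\times b$ and a $b\times c$ matrix. The *weighted rank* $R_\theta(T)$ is the infimum of $\sum_\rho q_\rho^\theta$ over all $K$ and all weightings $q_1,\dots,q_K$ of $\langle K\rangle$ for which $T\le\langle K\rangle$. It is monotone, subadditive and submultiplicative. Put
$$\nu(T)=\lim_{N\to\infty}R_\theta(T^{\otimes N})^{1/N}.$$

A *$\theta$-character* is a nonnegative function $\lambda$ on tensors with the following properties:

- It is monotone, additive under $\oplus$ and multiplicative under $\otimes$, and $\lambda(\langle1\rangle)=1$.
- Multiplying all weights by $q$ multiplies its value by $q^\theta$.

The next two lemmas are proved in Appendix A. The first is a weighted analogue of Strassen's duality [Str88].

**Lemma 10 (Duality).** If $T_0$ is a matrix multiplication tensor with $\nu(T_0)>1$, then $\nu(T_0)=\lambda(T_0)^\sigma$ for some $\sigma\in(0,1]$ and some $(\theta/\sigma)$-character $\lambda$.

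Say that $T$ *degenerates* to $U$ if multiplying each variable by an integer power of $\varepsilon$ turns $T$ into $U+O(\varepsilon)$. Weights stay unchanged.

**Lemma 11.** Let $\lambda$ be a $\theta$-character.

1. If $T$ degenerates to $U$, then $\lambda(U)\le\lambda(T)$.
2. Split the outputs of $U\ne0$ into two parts, and let $U^{(t)}$ have weight $\exp(t)$ on the first part and $\exp(-t)$ on the second. Then $\log\lambda(U^{(t)})$ is convex in $t$.

Fix a $\theta$-character and write
$$L(T)=\log\lambda(T),\qquad D(T)=L(T)-\log|T|.$$
A monotone, completely multiplicative function on the positive integers is a power function. Hence there are $e_1,e_2,r\in[0,1]$ with
$$L(\langle a,b,c\rangle)=(1-e_1)\log a+r\log b+(1-e_2)\log c.$$

**Proposition 12.** For sufficiently small $\theta$, every $\theta$-character satisfies $(\frac12+\theta)r\le e_1+e_2+\theta^{6/5}$.

*Proof of Theorem 9, assuming Proposition 12.* Let $T_0=\langle n,\lceil n^{1/2+\theta}\rceil,n\rangle$ with $n$ large. Suppose $\nu(T_0)>n^2$, and apply Lemma 10. Since $\lambda(T_0)\le n^3$, we have $\sigma\ge\frac23$. Proposition 12 with parameter $\theta/\sigma\in[\theta,\frac32\theta]$ gives
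$$\nu(T_0)\le\lambda(T_0)\le2n^{2+2\theta^{6/5}}.$$
So in either case $\nu(T_0)<n^{2+3\theta^{6/5}}$. A sufficiently high power of $T_0$ therefore has the required decomposition. ∎

We turn to Proposition 12. For the rest of this section, $\theta$ is small. Constants in $O(\cdot)$ are absolute, while those in $O_\theta(\cdot)$ may depend on $\theta$.

A tensor of ordinary rank $R$ satisfies $L(T)\le\log R+\theta\log|T|$. Thus Lemma 6 with $u=\sqrt\theta$ gives
$$(\tfrac12+\sqrt\theta)r-e_1-e_2\le4\theta.$$
We may assume $e_1+e_2\le(\frac12+\theta)r$, since otherwise the proposition holds. It follows that
$$e_1,e_2,r=O(\sqrt\theta).\tag{1}$$
Let $S$ be the power of $3$ in $[\theta^{-2},3\theta^{-2})$, and set
$$\ell=\log(1/\theta),\qquad\Delta=\theta^{1/2}\ell,\qquad\xi=\theta^{5/4}\ell^2.$$

### 3.2 Changing the Output Basis

We use three kinds of convolution, with indices starting at zero.

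- The *polynomial product* $P(a,b)$ multiplies polynomials with $a$ and $b$ coefficients. It has $a+b-1$ outputs.
- The *middle product* $M(a,b)$ has the $b$ outputs $\sum_{i<a}X_iY_{i+j}$, for $0\le j<b$.
- The *cyclic product* $G_K$ is multiplication modulo $t^K-1$ in the monomial basis.

Suppose the outputs of $T$ are arranged in $s$ blocks of length $h$. For $C\in\mathrm{GL}_s(\mathbb C)$, let $CT$ be the tensor obtained by applying $C\otimes I_h$ to the outputs, with all weights again equal to $1$. Call $T$ *$h$-flat* if:

1. $s\le\theta^{-O(1)}$;
2. every block arises from $\langle1,g,1\rangle\otimes M(h,h)$, for some $g\le\theta^{-O(1)}$, by input substitutions alone;
3. $D(T)\ge D(M(h,h))-O(\Delta)$.

**Lemma 13 (Basis Change).** If $T$ is $h$-flat, then $|L(CT)-L(T)|=O(\xi)$ for every $C\in\mathrm{GL}_s(\mathbb C)$.

*Proof.* **Reweighting.** Let $U$ be $h$-flat with $2s$ blocks, split into two halves of $s$ blocks. Put $f(t)=L(U^{(t)})-L(U)$. By condition 2 and (1), each unweighted block has value at most $\exp(O(\Delta))\lambda(M(h,h))$. Bounding $U^{(t)}$ by the direct sum of its blocks and using condition 3 gives
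$$f(t)\le\log\cosh(\theta t)+O(\Delta).$$
In particular, $f(\pm\theta^{-3/4})\le O(\Delta)$. The function $f$ is convex with $f(0)=0$, which also gives $f(t)\ge-f(-t)$. Hence
$$|f(t)|=O(|t|\,\theta^{3/4}\Delta)\qquad\text{for }|t|\le\theta^{-3/4}.\tag{2}$$

**Shears.** Write $U=(v,w)$ for the two halves. Let $U'=(v,w+Ev)$, where $E$ is any $s\times s$ matrix acting on blocks. Each of $U,U'$ is at most the other with weights multiplied by $s+1$. So $|L(U')-L(U)|=O(\theta\ell)$, and $U'$ is also $h$-flat.

Choose $t$ with $\exp(2t)=s/\theta$. When we form $U'^{(t)}$ from $U$, an output in $v$ serves total weight at most
$$\exp(t)+s\exp(-t)=(1+\theta)\exp(t),$$
and an output in $w$ serves weight $\exp(-t)$. Therefore $L(U'^{(t)})\le L(U^{(t)})+\theta^2$. Since $t=O(\ell)$, applying (2) to both tensors yields $L(U')\le L(U)+O(\xi)$. The inverse shear gives the reverse inequality.

**General matrices.** Let $J=\langle s,1,1\rangle\otimes M(h,h)$. It is $h$-flat by (1), and so $T\oplus J$ is $h$-flat by additivity. Write $T\oplus J=(v,w)$ and apply three shears, as in Whitehead's lemma:
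$$(v,w)\to(v,\;w+Cv)\to(-C^{-1}w,\;w+Cv)\to(-C^{-1}w,\;Cv).$$
Any change of basis on the blocks of $J$ can be absorbed into its first input. Thus
$$\lambda(J)+\lambda(CT)=(1\pm O(\xi))\,(\lambda(J)+\lambda(T)).$$
Finally, $\lambda(J)\le s\lambda(M(h,h))=O(\lambda(T))$, so we may cancel $\lambda(J)$. ∎

For odd $z$, put $x=(z+1)/2$ and define $P_z=P(x,x)$ and $M_z=M(x,z)$. Both have $z$ outputs.

**Lemma 14.** Let $h\ge S$ be a power of $3$, let $s\in[S,3S]$ be odd, and let $z=sh$. Then $P_z$, $M_z$ and $G_z$ are $h$-flat, with blocks of consecutive outputs.

*Proof.* Cut the first input into at most $s$ pieces of length $h$. The contribution of one piece to one block is a middle product $M(h,h)$ of reindexed or zero-padded inputs. This gives conditions 1 and 2.

For condition 3, put $u=h/S$. Then $M(h,h)\le\langle1,S,1\rangle\otimes M(u,h)$. Keeping runs of $h$ outputs separated by gaps of length $u$ shows that
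$$M(u,z')\ge\langle1,1,\lfloor z'/(h+u)\rfloor\rangle\otimes M(u,h).$$
For $Sh/3\le z'\le3Sh$, this keeps a $1-O(1/S)$ fraction of the outputs. Hence (1) gives $D(M(u,z'))\ge D(M(h,h))-O(\Delta)$.

Both $M_z$ and $G_z$ are at least $M(u,z-h)$. In $P_z$, keep the first $u$ and the last $u$ coefficients of $X$, and the first $x-h$ coefficients of $Y$. The two resulting products occupy disjoint outputs, so $P_z\ge\langle2,1,1\rangle\otimes M(u,x-2h)$. Each of these three restrictions loses an $O(1/S)$ fraction of the outputs, and condition 3 follows. ∎

**Lemma 15.** If $K$ is a power of $S$, then $D(G_K)\le O(\xi)\log K+O_\theta(1)$.

*Proof.* Let $h\ge S$ be a power of $S$. Reducing the output of $G_{Sh}$ modulo $t^h-\zeta$, for all $S$-th roots of unity $\zeta$, is a change of basis on blocks. By the Chinese remainder theorem, the result is the direct sum of the products modulo $t^h-\zeta$, up to input substitutions. Each summand becomes $G_h$ after rescaling variables. Lemmas 13 and 14 give $D(G_{Sh})\le D(G_h)+O(\xi)$. Now iterate. ∎

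### 3.3 Sums That Share a Leg

A sum of nonzero trilinear forms *shares* a leg if its summands use pairwise disjoint variables on each of the other two legs.

The next proof uses the separation construction of [Ope26, Proposition 3.1]. That construction begins with a Fourier transform, which would be expensive here. We start from $G_K$ instead and pay for it by Lemma 15.

**Lemma 16.** Let $T=T_1+\dots+T_c$ share the leg $X$ or the leg $Z$. Put $p=1-e_2$ in the first case and $p=r$ in the second. For every rational probability vector $\pi$,
$$L(T)\ge\sum_i\pi_iL(T_i)+(p-O(\xi))H(\pi).$$

*Proof.* First suppose there are $N$ summands of equal value. Choose a power $K$ of $S$ with $3N\le K\le3SN$. After negating output indices, the terms of $G_K$ are the triples of residues that sum to zero. In $G_K\otimes T$, keep only the following variables, where $g,j,u,v\in[N]$.

| Variables | Residue | Scaled by |
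|---|---|---|
| shared leg | $2g$ | $\varepsilon^{g^2}$ |
| second leg of $T_j$ | $u-2j$ | $\varepsilon^{ju-j^2}$ |
| third leg of $T_j$ | $-v$ | $\varepsilon^{-jv}$ |

As $K\ge3N$, a surviving term satisfies $u-v+2(g-j)=0$ over the integers. Its exponent of $\varepsilon$ is $g^2-j^2+j(u-v)=(g-j)^2$. In the limit we are left with $g=j$ and $u=v$.

This limit is the direct sum of the $T_j$, tensored with $\langle1,1,N\rangle$ or $\langle1,N,1\rangle$, respectively. Hence $L(G_K)+L(T)\ge L(T_1)+(1+p)\log N$. By Lemma 15,
$$L(T)\ge L(T_1)+(p-O(\xi))\log N-O_\theta(1).$$

In general, restrict $T^{\otimes q}$ to those summands in which each $T_i$ occurs $\pi_iq$ times. They share the same leg and have equal value, and there are $\exp(qH(\pi)-o(q))$ of them. Apply the special case, divide by $q$, and let $q\to\infty$. ∎

We need two ways to produce such sums. For a polynomial $A(t)$ with $a$ indeterminate coefficients, let $\mathsf T_b$ be the $(a+b-1)\times b$ matrix of multiplication by $A$ on polynomials of degree less than $b$. For $N\ge a$, let $\mathsf C_N$ be the matrix of multiplication by $A$ modulo $t^N-1$. Negating its indices transposes $\mathsf C_N$.

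Each of these matrices is a trilinear form in $A$, its rows and its columns. With $A=X$ and rows as outputs, $\mathsf T_b$ is $P(a,b)$ and its transpose is $M(a,b)$. With $A=Z$, the matrix and its transpose are $M(b,a)$ and $M(b,a)^\top$. A block triangular matrix degenerates to its diagonal blocks by scaling only rows and columns, and these blocks share the leg $A$.

Part (b) below is a cyclic form of [Ope26, Lemma 4.2].

**Lemma 17 (Splitting).**

(a) Suppose $ch\ge a$. After changes of basis on rows and columns, $I_c\otimes\mathsf T_{b+h}$ is block triangular with diagonal blocks $I_c\otimes\mathsf T_b$ and $\mathsf C_{ch}$. If $h$ divides the number of rows (columns) of $\mathsf T_b$, then the change on rows (columns) has the form $C\otimes I_h$.

(b) Let $g=a-1+b+b'$ and $c=\lfloor N/g\rfloor$. The leading $cg\times cg$ submatrix of $\mathsf C_N$ degenerates, by scaling rows and columns, to $c$ diagonal blocks $\mathsf T_b$ and $c$ diagonal blocks $\mathsf T_{b'}^\top$, up to the order of rows and columns.

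*Proof.* (a) Index the copies by the $c$-th roots of unity $\zeta$. In copy $\zeta$, multiplication by $A$ maps multiples of $t^h-\zeta$ to multiples of $t^h-\zeta$. In the bases $t^i(t^h-\zeta)$, it acts on them as $\mathsf T_b$. On the quotients it acts as multiplication on
$$\bigoplus_\zeta\mathbb C[t]/(t^h-\zeta)\cong\mathbb C[t]/(t^{ch}-1).$$
Complete both bases by the vectors $(\zeta^jt^i)_\zeta$ with $j<c$ and $i<h$, which represent the monomials $t^{jh+i}$. These formulas preserve exponents modulo $h$ and treat all residues alike, which proves the last assertion.

(b) Call a column *early* if its index modulo $g$ is less than $b$. Call a row *early* if its index modulo $g$ is less than $a+b-1$. Column $j$ meets only rows $j,\dots,j+a-1$ modulo $N$. So early columns meet only early rows, and the matrix is block triangular.

The early part of each period is $\mathsf T_b$. The other $b'$ rows of a period meet only the other $a+b'-1$ columns of that period. After reversing both orders, they form $\mathsf T_{b'}^\top$. ∎

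### 3.4 The Potential Argument

The map $T\mapsto\lambda(T^\top)$ is a $\theta$-character with $e_1$ and $e_2$ exchanged. It satisfies (1), so Lemmas 13–16 apply to it as well. Their conclusions are linear in $L$.

**From now on, replace $L(T)$ by $\frac12(L(T)+L(T^\top))$**, and change $D$ accordingly. Then $L$ is invariant under exchanging inputs, and both $e_1$ and $e_2$ become $e=(e_1+e_2)/2$. For a sum sharing $X$, Lemma 16 with $\pi_i=|T_i|/|T|$ reads
$$D(T)\ge\sum_i\pi_iD(T_i)-(e+O(\xi))H(\pi).\tag{3}$$

Fix a power of three $h\ge S$. Let $Q=S^2$ and $W=\langle Q,1,Q\rangle$, so that $D(W)=-2e\log Q$. If the outputs of $F$ form $j$ blocks of length $h$, then those of $W\otimes F$ form $Q^2j$ such blocks. Define
$$\Phi(F)=\sup_{C\in\mathrm{GL}_{Q^2j}(\mathbb C)}D\big(C(W\otimes F)\big)-D(W).$$
This is finite, and $\Phi(F^\top)=\Phi(F)$.

Let $s\in[S,3S]$ be odd, $z=sh$ and $x=(z+1)/2$. By Lemma 14 and (1), the tensors $W\otimes P_z$ and $W\otimes M_z$ are $h$-flat for both characters. So Lemma 13 gives, for $F\in\{P_z,M_z,M_z^\top\}$ and every $C$,
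$$D\big(C(W\otimes F)\big)-D(W)=D(F)\pm O(\xi),\qquad\text{hence}\qquad\Phi(F)=D(F)\pm O(\xi).\tag{4}$$
Our potential is $\Psi(s)=\Phi(P_{sh})+\Phi(M_{sh})$. Two claims control its growth.

**Claim 18 (More Outputs).** Let $(F,F^+)$ be $(P(a,b),P(a,b+h))$ or $(M(a,b),M(a,b+h))$. Suppose that $a\in\{x,x+h\}$ and $|F|=jh$ with $j\in\{s,s+1\}$. Then
$$(j+1)\Phi(F^+)\ge j\Phi(F)+\tfrac12\Psi(s)-e-O(\xi\ell).$$

*Proof.* Let $V$ be the tensor of $\mathsf C_{Qh}$ with $A=X$. Keep only the first $x$ coefficients of $X$, and apply Lemma 17(b) with lengths $x$ and $z$, so that the period is $2z$. We obtain $\lfloor Q/(2s)\rfloor$ copies each of $P_z$ and $M_z$, sharing $X$. They hold a $1-O(1/S)$ fraction of the outputs of $V$. By (3) and (4),
$$D(V)\ge\tfrac12\Psi(s)-e\log(Q/s)-O(\xi\ell).\tag{5}$$

Now apply Lemma 17(a) with $c=Q$ to $\langle1,1,Q\rangle\otimes F^+$, and tensor with $\langle Q,1,1\rangle$. In a suitable block basis, $W\otimes F^+$ becomes block triangular with diagonal parts $W\otimes F$ and $\langle Q,1,1\rangle\otimes V$. A further change of block basis on the outputs of the first part preserves this shape.

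Hence for every $C$ there is a $C'$ such that $C'(W\otimes F^+)$, after an input substitution, degenerates to the sum of $C(W\otimes F)$ and $\langle Q,1,1\rangle\otimes V$, sharing $X$. Their output counts are in ratio $j:1$, and the corresponding distribution satisfies $(j+1)H(\pi)\le1+\log(j+1)$. Applying (3) and taking the supremum over $C$ gives
$$\begin{aligned}(j+1)\big(\Phi(F^+)-2e\log Q\big)\ge{}& j\big(\Phi(F)-2e\log Q\big)+D(V)-e\log Q\\&-e\big(1+\log(j+1)\big)-O(\xi\ell).\end{aligned}$$
Insert (5). The terms in $\log Q$ cancel, and $\log((j+1)/s)=O(1/S)=O(\xi)$. ∎

**Claim 19 (Longer Inputs).** $\;s\,\Phi(M(x+h,z))\ge s\,\Phi(M_z)+r-O(\xi\ell)$.

*Proof.* Use Lemma 17 with $A=Z$ and $a=z$. Apply part (a) with $b=x$ and $c=2s$. Then apply part (b) to $\mathsf C_{2z}$ with $b=b'=x$, so that the period is exactly $2z$. This takes $\langle1,2s,1\rangle\otimes M(x+h,z)$ to the sum of
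$$\langle1,2s,1\rangle\otimes M_z,\qquad M_z,\qquad M_z^\top,$$
sharing $Z$. No step touches the outputs, so the construction survives tensoring with $W$ and applying any $C$.

Put $L_0=L(C(W\otimes M_z))$. The three summands then have $L$-values $L_0+r\log(2s)$, $L_0$ and, by (4), $L_0\pm O(\xi)$. Apply Lemma 16 with $\pi=(2s,1,1)/(2s+2)$. Since $\pi_1\log(2s)+H(\pi)=\log(2s+2)$ and $H(\pi)=O(\ell/s)$, we get
$$r\log(2s)+L\big(C(W\otimes M(x+h,z))\big)\ge L_0+r\log(2s+2)-O(\xi\ell/s).$$
Take the supremum over $C$, multiply by $s$, and use $s\log(1+1/s)=1-O(1/S)$. ∎

*Proof of Proposition 12.* Let $s\in[S,3S-2]$ be odd. Two applications of Claim 18, with an exchange of inputs between them, lead from $P(x,x)$ to $P(x+h,x+h)=P_{z+2h}$. Claim 19, followed by two applications of Claim 18, leads from $M(x,z)$ to $M(x+h,z+2h)=M_{z+2h}$. Thus
$$\begin{aligned}(s+2)\Phi(P_{z+2h})&\ge s\Phi(P_z)+\Psi(s)-2e-O(\xi\ell),\\(s+2)\Phi(M_{z+2h})&\ge s\Phi(M_z)+\Psi(s)-2e+r-O(\xi\ell).\end{aligned}$$
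Adding these inequalities gives
$$\Psi(s+2)-\Psi(s)\ge\frac{r-4e-O(\xi\ell)}{s+2}.$$

Suppose $r\ge4e$, and put $E(z)=D(P_z)+D(M_z)$. Sum over $s=S,S+2,\dots,3S-2$. The values $1/(s+2)$ add up to a number in $[\frac13,1]$, so (4) yields
$$E(3Sh)-E(Sh)\ge\tfrac13(r-4e)-O(\xi\ell).$$
This holds for every power of three $h\ge S$, and $E$ does not depend on $h$. So these inequalities telescope.

On the other hand, $P_z,M_z\le G_K$ for a power $K$ of $S$ with $2z\le K\le2Sz$. Lemma 15 then gives $E(z)\le O(\xi)\log z+O_\theta(1)$. Letting $h\to\infty$, we conclude that $r\le4e+O(\xi\ell)$. This bound is trivial when $r<4e$.

Together with (1), it gives
$$(\tfrac12+\theta)r\le e_1+e_2+O(\theta^{5/4}\ell^3)\le e_1+e_2+\theta^{6/5}$$
for sufficiently small $\theta$. ∎

## 4 Multiplying a Sparse Matrix by a Dense Matrix

*Proof of Theorem 5.* Let $A$ be the sparse matrix and $B$ the dense one. Take $\theta=c\kappa^5$ for a small absolute constant $c$. Fix the identity of Theorem 9, and put $\Gamma=a^{2+3\theta^{6/5}}$. The identity has at most $\Gamma$ terms, and $ad\le a^2\le\Gamma$.

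**Setup.** Let $b=a^N$ be the least power of $a$ with $b\ge n^{1/(1+2\theta)}$. Then $d^N\ge\sqrt n$. Shift the rows and the columns of $A$ cyclically by independent uniform amounts, and shift the rows of $B$ to match. Each position of $A$ is now nonzero with probability at most $n^{-\kappa}$. The row shift is undone at the end.

Put $G=\lceil n/b\rceil=\Omega(n^\theta)$. After padding, cut $A$ into $b\times b$ tiles $A_{IJ}$ and $B$ into $b\times d^N$ tiles $B_J$, where $I,J\in[G]$.

The $N$-th tensor power of the identity has terms indexed by words $\rho=(\rho_1,\dots,\rho_N)$. Substitute $Z=A_{IJ}$ and $Y=B_J^\top$. The coefficient of $X_{il}$ is then $(A_{IJ}B_J)_{il}$. So the $I$-th tile of $AB$ is the coefficient array of
$$\sum_\rho f_\rho(X)\sum_Jc_\rho(A_{IJ})\,g_\rho(B_J^\top).\tag{6}$$

**The Algorithm.** We apply each tensor power of a linear map one factor at a time, as in Yates' algorithm.

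1. For each $J$, compute all values $g_\rho(B_J^\top)$.
2. For each $(I,J)$, compute the nonzero values $c_\rho(A_{IJ})$. Store every intermediate vector as a sorted list of its nonzero entries. Add each result, multiplied by $g_\rho(B_J^\top)$, to the inner sum in (6).
3. For each $I$, expand the outer sum in (6).

**Running Time.** In steps 1 and 3, all vectors have length at most $\Gamma^N$. These steps take time $\widetilde O(G\Gamma^N)$.

Step 2 takes time $\widetilde O(1)$ per nonzero intermediate entry. After $j$ factors, an entry is indexed by $\rho_1,\dots,\rho_j$ and one of $a^{2(N-j)}$ remaining positions. It depends on $q=q_{\rho_1}\cdots q_{\rho_j}$ positions of $A$. It is therefore nonzero with probability at most $\min\{1,n^{-\kappa}q\}\le n^{-\kappa\theta}q^\theta$. The expected number of nonzero entries per tile at this stage is at most
$$n^{-\kappa\theta}\,\Gamma^j a^{2(N-j)}\le n^{-\kappa\theta}\Gamma^N.$$

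Since $G^2\Gamma^N=O(n^{2+3\theta^{6/5}})$ and $1/G=O(n^{-\kappa\theta})$, the total expected time is
$$\widetilde O\big(n^{2-\kappa\theta+3\theta^{6/5}}\big).$$
The saving in the exponent is $c(1-3c^{1/5})\kappa^6=\Omega(\kappa^6)$.

**Arithmetic.** The identity, together with its pattern of zero coefficients, is a system of polynomial equations over $\mathbb Q$. By the Nullstellensatz, it has a solution in a fixed number field. We represent field elements by coordinate vectors of constant length and clear denominators. Each of the $O(\log n)$ levels increases magnitudes by a constant factor. Thus the computation is exact and, on the word RAM, uses $O(\log n)$-bit integers. ∎

Restarting runs that take too long gives the time bound with high probability, at the cost of a logarithmic factor.

## 5 A Leaner Robustifying Reduction

We follow the plan of [BFN26]: assign a budget to each column, then sketch columns of equal budget together. A threshold search replaces their knapsack computation, and Lemma 8 saves the logarithmic factor.

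*Proof of Theorem 4.* Let $X=AB$, with columns $X_j$. Let $\mathcal T$ consist of $0$ and the powers of two below $2n$. Apply the sketches of Lemma 7 to $A$, and multiply the results by $B$. In time $O(m\log^2n)$, this gives numbers with
$$\tfrac1{64}\|(X_j)_{-512t}\|_2^2\le v_{j,t}\le\|(X_j)_{-t}\|_2^2\qquad(j\in[n],\ t\in\mathcal T).$$
We set $v_{j,t}=0$ for $t\ge n$.

**Budgets.** For $\tau\ge0$, let $t_j(\tau)$ be the least $t\in\mathcal T$ with $64v_{j,t}\le\tau(t+1)$. Choose the least $\tau$ with $\sum_jt_j(\tau)\le130k$, and put $t_j=t_j(\tau)$. Sorting the values $64v_{j,t}/(t+1)$ and using binary search finds $\tau$ in time $O(n\log^2n)$.

We claim that $\tau\le\tau^*:=\|X_{-k}\|_F^2/k$. Suppose column $j$ contains $k_j$ of the $k$ largest entries of $X$, and its other entries have squared norm $E_j$. Put $u_j=k_j+64E_j/\tau^*$, reading $0/0$ as $0$.

If $u_j<1$, then $t_j(\tau^*)=0$. Otherwise, every $t\in\mathcal T$ with $t\ge\min\{u_j,n\}$ satisfies the defining inequality, so $t_j(\tau^*)\le2u_j$. Since $\sum_ju_j\le65k$, the claim follows. Consequently,
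$$\|(X_j)_{-512t_j}\|_2^2\le\tau^*(t_j+1).\tag{7}$$

**Recovery.** If $t_j=0$, output a zero column. Otherwise, recover $X_j$ by Lemma 8 with $s=512t_j$. In both cases, (7) bounds every entrywise error by $\sqrt{\tau^*}$. Decoding takes total time $k\operatorname{polylog}n$.

**Computing the Sketches.** Fix a budget $t>0$, and let $H_t$ be its sketch matrix. At most $130k/t$ columns have this budget. Split them into $O(1)$ sets $J$ of size at most $k$.

The matrix $H_tA$ has $O(t\log n)$ rows and is computed in time $O(m\log n)$. It has $O(\operatorname{nnz}(A)\log n)$ nonzeros, with at most $\operatorname{nnz}(A)$ in any row. Group its rows greedily so that each group has at most $\operatorname{nnz}(A)$ nonzeros and at most $\min\{n,\lfloor k/|J|\rfloor\}=\Omega(t)$ rows. This creates $O(\log n)$ groups.

Each group, multiplied by the columns $J$ of $B$, is a compressed product. There are $O(\log n)$ budgets, and hence $O(\log^2n)$ products in total. ∎

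### 5.1 Consequences of the Reduction

*Proof of Theorem 2.* Let $\gamma\le\frac1{10}$ be valid in Theorem 5 for $\kappa=\frac12$, and put $\delta=\gamma/24$. By Theorem 4, it suffices to evaluate a compressed product of dimensions $x\times y\times z$.

Each inner index carries at most $x+z\le2k$ nonzeros. Split the inner indices into $O(1+m/k)$ groups with $O(k)$ nonzeros each. We handle one group in time $\widetilde O(k^{4/3-\delta})$ and add up the results.

By transposing, assume $z\le x$, so that $z\le\sqrt k$. If $z\le k^{1/3-\delta}$, the naive algorithm takes time $O(kz)$ and we are done. Otherwise $x\le k^{2/3+\delta}$.

As in [YZ05], treat naively all inner indices whose column in the left factor has at most $k^{1/3-\delta}$ nonzeros. This costs $O(k^{4/3-\delta})$ and leaves $O(k^{2/3+\delta})$ inner indices. Write $z=k^{1/3+t}$, where $t\le\frac16$.

*Case 1: $t\le12\delta$.* Put $N=\lceil k^{2/3}\rceil$. The left factor splits into $O(k^{2\delta})$ matrices of size $N\times N$, each with at most $N^{3/2}$ nonzeros. The right factor splits into $O(k^{12\delta})$ strips of width at most $\sqrt N$. By Theorem 5, the time is
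$$\widetilde O(k^{14\delta}N^{2-\gamma})=\widetilde O(k^{4/3-2\delta}).$$

*Case 2: $t>12\delta$.* We multiply densely, using $x\le k^{2/3-t}$. Lemma 6 gives $\omega(\frac23,\frac23,\frac13)=\frac43$ and $\omega(\frac12,\frac23,\frac12)\le\frac\omega2+\frac16\le\frac{31}{24}$. By convexity,
$$\omega(\tfrac23-t,\tfrac23+\delta,\tfrac13+t)\le(1-6t)\cdot\tfrac43+6t\cdot\tfrac{31}{24}+\delta=\tfrac43-\tfrac t4+\delta\le\tfrac43-2\delta.$$

Both cases fit the claimed bound. ∎

*Proof of Corollary 3.* Run Theorem 2 for $k=1,2,4,\dots$, capped at $n^2$. Check each $O(k)$-sparse answer with $O(\log n)$ rounds of Freivalds' test, in time $\widetilde O(m+k)$. Once $k\ge m_{\rm out}$, the permitted error is zero and the answer is exact. ∎

## A Tools for Weighted Characters

*Proof of Lemma 10.* We use the classical smoothing procedure for seminorms (see [BGR84]). Call a nonnegative function $\mu$ on tensors *admissible* if:

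- it is monotone, subadditive and submultiplicative;
- $\mu(\langle1\rangle)=1$ and $\mu(T^{\otimes N})=\mu(T)^N$;
- multiplying all weights by $q$ multiplies its value by $q^\theta$.

The function $\nu$ is admissible. Only subadditivity needs comment. It follows by expanding $(T\oplus U)^{\otimes N}$ binomially and using $R_\theta(T^{\otimes j})\le O_{T,\epsilon}(1)(\nu(T)+\epsilon)^j$, and likewise for $U$.

Every nonzero tensor $A$ is at least a weighted copy of $\langle1\rangle$, so $\mu(A)>0$ for admissible $\mu$. Define
$$\mu_A(U)=\lim_{N\to\infty}\mu(U\otimes A^{\otimes N})/\mu(A)^N.$$
The sequence is nonincreasing, so the limit exists and $\mu_A\le\mu$. The function $\mu_A$ is again admissible. For submultiplicativity and the power rule, distribute the copies of $A$ evenly among the factors. The other properties pass directly to the limit.

Shifting $N$ by one gives $\mu_A(A\otimes U)=\mu(A)\mu_A(U)$. Consider the admissible functions that satisfy $\mu(T_0\otimes U)=\nu(T_0)\mu(U)$ for all $U$. This family contains $\nu_{T_0}$. It is closed under $\mu\mapsto\mu_A$ and under pointwise infima of chains. By Zorn's lemma it has a minimal member $\mu$. For every $A\ne0$, minimality gives
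$$\mu(U)=\mu_A(U)\le\mu(U\otimes A)/\mu(A)\le\mu(U).$$
So $\mu$ is multiplicative.

It follows that $\mu(\langle K\rangle)=K^\sigma$ for some $\sigma\in[0,1]$. Since $\mu(T_0)=\nu(T_0)>1$ and $T_0\le\langle K\rangle$ for some $K$, we have $\sigma>0$. Put $\lambda=\mu^{1/\sigma}$.

It remains to check additivity. The binomial expansion of $(T\oplus U)^{\otimes N}$ has $N+1$ terms. Hence $\lambda(T\oplus U)^N$ is within a factor $(N+1)^{1/\sigma}$ of $\max_j\binom Nj\lambda(T)^j\lambda(U)^{N-j}$. Taking $N$-th roots and letting $N\to\infty$ gives $\lambda(T\oplus U)=\lambda(T)+\lambda(U)$. ∎

*Proof of Lemma 11.* (1) The $N$-th power of the scaled tensor is a polynomial in $\varepsilon$ of degree $O(N)$ with constant term $U^{\otimes N}$. Interpolate this term from $O(N)$ nonzero values of $\varepsilon$. Each output of each copy of $T^{\otimes N}$ serves only the corresponding output of $U^{\otimes N}$, so weights are respected. Therefore $\lambda(U)^N\le O(N)\lambda(T)^N$. Let $N\to\infty$.

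(2) Let $U_{N,j}$ consist of the outputs of $U^{\otimes N}$ that have exactly $j$ factors from the first part. In $(U^{(t)})^{\otimes N}$, these outputs have weight $\exp((2j-N)t)$. That tensor is at least each of its $N+1$ classes, and at most their direct sum. Hence
$$\log\lambda(U^{(t)})=\lim_{N\to\infty}\frac1N\max_j\big(\log\lambda(U_{N,j})+\theta(2j-N)t\big),$$
where $j$ ranges over the nonzero classes. This is a limit of convex functions of $t$, and so it is convex. ∎
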